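# Asymptotic expansions of relative quantum invariants up to cone angle $2\pi$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wong and Yang conjectured asymptotic expansions for the relative Reshetikhin–Turaev and Turaev–Viro invariants, and proved cases of them for small cone angles. We prove the expansions for cone angles up to $2\pi$, under local hypotheses with absolute constants. At $2\pi$, the conjectured leading coefficient has to be corrected by an explicit factor. As a consequence, the Chen–Yang volume conjecture and its torsion refinement hold for three classes: integral fillings of fundamental shadow link complements along slopes longer than an absolute constant; manifolds with an ideal triangulation whose valences all exceed an absolute constant; and asymptotically almost all random gluings of truncated tetrahedra.

## 1 Introduction

Volume conjectures, beginning with Kashaev's [K], predict that quantum invariants of a hyperbolic 3-manifold grow exponentially at a rate given by its volume. Chen and Yang [CY] formulated one for the Reshetikhin–Turaev and Turaev–Viro invariants. Its relative versions [WY1, Y] match colorings with cone metrics, and the trivial color corresponds to the smooth metric, of cone angle $2\pi$. Wong and Yang [WY] refined these to asymptotic expansions involving adjoint twisted Reidemeister torsions. They proved the expansions for cone angles below a threshold depending on the manifold.

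For fillings of a fundamental shadow link complement, Pandey and Wong [PW1] reached all cone angles less than $\pi$, and Shen [S] reached $2\pi$, when the filling is long in a sense depending on the link. Meng, Wu, T. Yang and Y. Yang [MWYY] treated all cone angles, provided that the volume drops by less than a constant depending on the link. For manifolds with totally geodesic boundary, Meng, Wu and Y. Yang [MWY] proved the Chen–Yang conjecture, with the torsion term, for triangulations with a single edge.

In this paper we replace these global conditions by conditions on one cusp or one edge at a time. They involve two absolute constants $\varepsilon_0,\varepsilon_1>0$, and restrict neither the size of the manifold nor the total drop in volume.

Throughout, $r$ is odd, $\mathbf i=\sqrt{-1}$ and $q=e^{2\pi\mathbf i/r}$. To a color $b\in\{0,\dots,r-2\}$ we attach
$$\mu=\operatorname{sign}\Big(b-\frac r2\Big),\qquad \theta=\mu\Big(\frac{4\pi b}{r}-2\pi\Big),\qquad n=\begin{cases}b+1&\mu=-1,\\ r-1-b&\mu=1.\end{cases}$$
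We consider sequences of colorings $\mathbf b=(b_e)_{e\in E}$ in which each $\mu_e$ is constant and each $\theta_e$ converges to some $\theta_e^\infty\in[0,2\pi]$. The dependence on $r$ is suppressed. Put $E_{2\pi}=\{e:\theta_e^\infty=2\pi\}$.

### 1.1 Asymptotic expansion of the relative Reshetikhin–Turaev invariants

Consider a fundamental shadow link built from a set $T$ of truncated tetrahedra, with components indexed by $E$. Let $d_e$ be the number of tetrahedron edges making up the component $e$. Let $u_e$, $v_e$ and $\iota_e$ be its meridian, preferred longitude and mutation number [WY, §3.1].

Let $M$ be obtained by filling along all the slopes $m_e=p_eu_e+v_e$, where $p_e\in\mathbb Z$. Let $L$ consist of the cores, framed by $\gamma_e=-u_e+q_em_e$ and colored by even integers. Put
$$P_e=p_e+\frac{\iota_e}2,\qquad \sigma_e=\sqrt{d_e^2+4P_e^2}.$$
Then $\sigma_e$ is the length of $m_e$ on the cusp torus where $u_e$ has length $2$.

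Write $M_\theta$ for the cone manifold with cone angles $\theta$, $\mathrm H$ for its logarithmic holonomies, and $\mathbb T$ for the adjoint torsion of $M\smallsetminus L$ with respect to $(m_e)$.

**Conjecture 1.1** ([WY]). There are constants $\zeta_r$ of norm $1$, independent of the geometric structure, such that
$$\mathrm{RT}_r(M,L,\mathbf b)=\zeta_r\frac{e^{\frac12\sum_e\mu_e\mathrm H(\gamma_e)}}{\sqrt{\pm\mathbb T}}\,e^{\frac r{4\pi}(\mathrm{Vol}(M_\theta)+\mathbf i\,\mathrm{CS}(M_\theta))}\Big(1+O\Big(\frac1r\Big)\Big).\tag{1.1}$$

**Theorem 1.2.** Suppose that $\theta_e^\infty<\varepsilon_0\sigma_e$ for all $e$. Then for large $r$ the complete structure deforms to a cone metric $M_\theta$, and (1.1) holds with its right side multiplied by $\prod_{e\in E_{2\pi}}(1-e^{-n_e\mathrm H(u_e)})$.

**Corollary 1.3.** If $\sigma_e>2\pi/\varepsilon_0$ for all $e$, then $M$ is hyperbolic and
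$$\mathrm{RT}_r(M)=\frac{\zeta_r}{\sqrt{\pm\mathrm{Tor}(M)}}\,e^{\frac r{4\pi}(\mathrm{Vol}(M)+\mathbf i\,\mathrm{CS}(M))}\Big(1+O\Big(\frac1r\Big)\Big),\qquad|\zeta_r|=1.$$

### 1.2 Asymptotic expansion of the relative Turaev–Viro invariants

Let $N$ be a compact orientable 3-manifold with an ideal triangulation. Let $T$ and $E$ be the sets of tetrahedra and edges, $d_e$ the valence of $e$, and $\chi=\chi(N)=|E|-|T|$.

Write $N_\theta$ for the hyperbolic polyhedral metric with cone angles $\theta$, which is unique if it exists [LY], and $l_e$ for its edge lengths. Now $\mathbb T$ is the adjoint torsion of the complement of the doubled edges in the double $DN$, with respect to their meridians. Put
$$C_r=(-1)^{\chi(r+1)/2}\,2^{\operatorname{rank}\mathrm H_2(N;\mathbb Z_2)}\,(4\pi)^{-\chi}\,r^{3\chi/2}.$$

**Conjecture 1.4** ([WY], with the phase made explicit).
$$\mathrm{TV}_r(N,E,\mathbf b)=C_r\frac{e^{-\sum_e\mu_el_e}}{\sqrt{|\mathbb T|}}\,e^{\frac r{2\pi}\mathrm{Vol}(N_\theta)}\Big(1+O\Big(\frac1r\Big)\Big).\tag{1.2}$$

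Call $e$ *ordinary* if $\theta_e^\infty<\varepsilon_0d_e$, and *exceptional* otherwise. Each tetrahedron has six edge *slots*. Call a tetrahedron *special* if one of its slots belongs to an exceptional edge. Let $d'_e$ be the number of slots of $e$ that lie in special tetrahedra.

**Theorem 1.5.** Suppose that exceptional edges have valence at least $3$, that no tetrahedron has two exceptional slots, and that $d'_e\le\varepsilon_1d_e$ for every ordinary edge $e$. Then $N_\theta$ exists for large $r$, and (1.2) holds with its right side multiplied by $\prod_{e\in E_{2\pi}}(1-e^{-2n_el_e})$.

**Corollary 1.6.** There is an absolute constant $d_0$ such that Theorem 1.5 applies to all $\theta^\infty\in[0,2\pi]^E$ in each of the following cases.

1. Every edge has valence at least $d_0$.
2. The dual graph is simple, and none of its connected subgraphs with at most $d_0$ edges contains two cycles.

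In both cases $N$ is hyperbolic with totally geodesic boundary, and
$$\mathrm{TV}_r(N)=\frac{C_r}{\sqrt{|\mathrm{Tor}(DN)|}}\,e^{\frac r{2\pi}\mathrm{Vol}(N)}\Big(1+O\Big(\frac1r\Big)\Big).$$
Case 2 holds with probability tending to $1$ for the random manifolds of Petri and Raimbault [PR].

**Remark 1.7.** The extra factors equal $1$ when all $\theta_e^\infty<2\pi$. For $\mathbf b=0$ they cannot be omitted, so the conjectures need this correction. For fixed colors, the correction is already visible in the formulas of [S, MWY].

**Remark 1.8.** We do not prove the corrected conjectures in full: short slopes and clusters of edges of small valence remain open. We have not computed the constants, so the one-edge manifolds with few tetrahedra in [MWY] are not recovered.

**Remark 1.9.** The reflection symmetry used in Section 3 was conjectured by Chen and Murakami [CM]. Exponentially accurate forms of it were proved in [S, MWYY], and an exact form in [MWY]. Lemma 3.2 is a version of the latter for one complex color. Using the symmetry to enlarge the color lattice also comes from [MWYY, MWY]. The new ingredients are the estimate of Lemma 3.3, over the whole range of one color, and the localization of errors in Section 4, which is in the spirit of the Peierls argument.

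## 2 Preliminaries

Put $h=2\pi/r$. We write $|\cdot|$ for the sup norm and $\|\cdot\|$ for the Euclidean norm. For $z\in\mathbb C^E$ and $t\in T$, the vector $z_t\in\mathbb C^6$ lists the values of $z$ on the slots of $t$.

### 2.1 Adjoint twisted Reidemeister torsion and Gram matrices

Let $\mathbb G(z)$ be the symmetric $4\times4$ matrix with diagonal entries $1$ and entries $-\cosh z_1,\dots,-\cosh z_6$ in positions $12,13,23,34,24,14$. By [WY2], as recalled in [WY, §2.1], in the settings of §1.1 and §1.2 respectively,
$$\mathbb T=\pm8^{|T|}\det\Big(\frac{\partial\mathrm H(m_e)}{\partial\mathrm H(u_{e'})}\Big)\prod_t\sqrt{\det\mathbb G\big(\tfrac12\mathrm H(u)_t\big)},\tag{2.1}$$
$$|\mathbb T|=2^{3|T|-|E|}\Big|\det\Big(\frac{\partial\theta_e}{\partial l_{e'}}\Big)\Big|\prod_t\sqrt{|\det\mathbb G(l_t)|}.\tag{2.2}$$
If all cone angles are $2\pi$, Porti's surgery formula gives
$$\mathrm{Tor}(M)=\pm\mathbb T\prod_e\Big(2\sinh\frac{\mathrm H(u_e)}2\Big)^{-2},\qquad\mathrm{Tor}(DN)=\pm\mathbb T\prod_e(2\sinh l_e)^{-2}.\tag{2.3}$$

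### 2.2 Hyperideal tetrahedra

Let the faces of a tetrahedron be $f_1=\{1,2,3\}$, $f_2=\{1,5,6\}$, $f_3=\{2,4,6\}$ and $f_4=\{3,4,5\}$. Every $l\in\mathbb R_{>0}^6$ with $\det\mathbb G(l)<0$ is the length vector of a truncated hyperideal tetrahedron [LY]. By the cosine law, its dihedral angles satisfy
$$\sin\phi_k=\sinh l_k\sqrt{-\det\mathbb G(l)/(D_kD_k')},\tag{2.4}$$
where $D_k,D_k'<0$ are the principal minors belonging to the two faces containing $k$. The co-volume $\mathrm{Cov}=\mathrm{Vol}+\frac12\sum\phi_kl_k$ satisfies $\partial\mathrm{Cov}/\partial l_k=\phi_k/2$.

At $l=(y,0,\dots,0)$ the cosine law gives
$$\det\mathbb G=-8(1+\cosh y),\qquad\cos\frac{\phi_1}2=\frac1{\cosh(y/2)},\qquad\phi_2=\dots=\phi_6=0.\tag{2.5}$$

### 2.3 The double sine function

Let $\Lambda(u)=-\int_0^u\log(2\sin\xi)\,d\xi$ on the strip $0<\operatorname{Re}u<\pi$. On the real line, $\Lambda$ denotes the Lobachevsky function. Put $v_8=8\Lambda(\pi/4)$. We use the double sine function [R] in the form
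$$\log\psi(u)=\int_0^\infty\Big(\frac{\sinh((2u-\pi)t)}{2\sinh(ht)\sinh(\pi t)}-\frac{2u-\pi}{2\pi ht}\Big)\frac{dt}t.$$
It extends meromorphically, is holomorphic for $\operatorname{Re}u<\pi+\frac h2$, and vanishes at $-\frac h2,-\frac{3h}2,\dots$. It satisfies
$$\psi(u-\tfrac h2)=2\sin u\;\psi(u+\tfrac h2),\qquad\psi(u)\psi(\pi-u)=1,\qquad\log\psi(u)=\frac{\Lambda(u)}h+O(h),\tag{2.6}$$
the last uniformly on compact subsets of the strip.

Put $\widehat\Lambda(s+\mathbf it)=\int_s^{\pi/2}\log|2\sin(\xi+\mathbf it)|\,d\xi$. This is continuous on $\mathbb C$ and equals $\operatorname{Re}\Lambda$ on the strip. Uniformly on compact subsets of $\operatorname{Re}u<\pi$,
$$h\log|\psi(u)|\le\widehat\Lambda(u)+o(1).\tag{2.7}$$
To see this for $\operatorname{Re}u<\pi/2$, move $u$ to within $h$ of the line $\operatorname{Re}u=\pi/2$ by (2.6). Then bound the resulting Riemann sum of $\log|2\sin|$ by that of the continuous function $\max(\log|2\sin|,-B)$, with $B$ large.

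Directly from the definition,
$$\widehat\Lambda(s+\mathbf it)+\widehat\Lambda(\tfrac\pi2-s-\mathbf it)=\tfrac\pi2|t|+g_t(s),\qquad g_t(s):=\int_0^s\operatorname{artanh}\frac{\cos2\xi}{\cosh2t}\,d\xi.\tag{2.8}$$
The function $g_t$ is odd and satisfies $g_t(s+\frac\pi2)=-g_t(s)$. It attains its maximum $\bar g(t)>0$ only at $s\equiv\frac\pi4\pmod\pi$, and $\bar g(t)\to0$ as $t\to\infty$. For $t>0$ and $0\le s\le\frac\pi2$, the $t$-derivative of (2.8) is $-\arg\cot(s+\mathbf it)\in[0,\frac\pi2]$. Hence
$$-\tfrac\pi2\le\partial_tg_t(s)\le0.\tag{2.9}$$

### 2.4 Quantum $6j$-symbols and their potential function

We follow the conventions of [Y]. Let $T_i$ be half the sum of the colors over $f_i$. Let $Q_j$ be half their sum over $G_1=\{1,2,4,5\}$, $G_2=\{1,3,4,6\}$ and $G_3=\{2,3,5,6\}$. The $6j$-symbol of an admissible coloring is
$$\mathbf i^{-\sum a_k}\prod_{i=1}^4\Delta(a_{f_i})\sum_k\frac{(-1)^k[k+1]!}{\prod_{i=1}^4[k-T_i]!\prod_{j=1}^3[Q_j-k]!}.$$
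Put $Q_4=r-2$ and $G_4=\emptyset$.

We encode a color $a$ by $x=h(a+1)-\pi$, which lies in $X=h(\mathbb Z+\frac12)\cap(-\pi,\pi)$. Exactly one of $\pm x$ encodes an even color. For $z\in\mathbb C^6$ and $w\in\mathbb C$, put
$$\alpha_i=\frac\pi4+w+\frac14\sum_{k=1}^6z_k-\frac12\sum_{k\in f_i}z_k,\qquad\beta_j=\frac\pi4-w-\frac14\sum_{k=1}^6z_k+\frac12\sum_{k\in G_j}z_k,$$
$$F(z,w)=\prod_{i,j=1}^4\psi(\alpha_i+\beta_j)^{-1/2}\prod_{i=1}^4\psi(\alpha_i+\tfrac h4)\,\psi(\beta_i+\tfrac h4),$$
$$V(z,w)=\sum_{i=1}^4\big(\Lambda(\alpha_i)+\Lambda(\beta_i)\big)-\frac12\sum_{i,j=1}^4\Lambda(\alpha_i+\beta_j).$$
Define $w_k$ by $\alpha_3+\frac h4=h(k-T_3+\frac12)$. At $(x,w_k)$, the arguments of $\psi$ in $F$ are $h(m+\frac12)$ with $m=Q_j-T_i$, $k-T_i$ and $Q_j-k$.

For an admissible even coloring, let
$$J(x)=\sum_{k=\max T_i}^{\min Q_j}F(x,w_k).$$
The sixteen numbers $Q_j-T_i$ form four quadruples, each depending on one face, and the square root is taken face by face. Set $J=0$ on inadmissible even colorings. Extend $J$ to $X^6$ so that it is **even in each variable**.

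Write $\{y\}=2\sin(hy)$. Then $\{m\}!=\psi(\frac h2)/\psi(h(m+\frac12))$ and $(-1)^k\{k+1\}!\,\{r-2-k\}!=(-1)^{(r+1)/2}r$. So the $6j$-symbol equals $(-1)^{(r+1)/2}\frac{2\sin h}rJ(x)$ times one factor for each face. That factor depends only on the colors of the face, and its square is $(-1)^{(r+1)/2}$. When the $4|T|$ faces are matched in pairs, we therefore get
$$\prod_{t\in T}(6j)_t=\Big((-1)^{\frac{r+1}2}\frac{2\sin h}r\Big)^{|T|}\prod_{t\in T}J(x_t).\tag{2.10}$$
The edge weight $\mathrm H(a,b)=(-1)^{a+b}[(a+1)(b+1)]$ is also even in $x$:
$$\mathrm H(a,b)=(-1)^{\frac{r+1}2}\frac{\omega(x)}{\sin h},\qquad\omega(x)=\sin\frac{\pi x}h\,\sin nx.\tag{2.11}$$

We recall two results. The function $U$ of [BY, WY] is $2\pi^2+2\mathbf iV$ after a linear change of variables.

**Theorem 2.1** ([BY, Theorem 3.5]; [CM, Lemma 3]; [WY, Lemma 3.5]). For $z$ near $0$, let $w(z)$ be the critical point of $V(z,\cdot)$ near $0$, and let $W(z)=V(z,w(z))$. For all choices of signs,
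$$W(\pm\mathbf il_1,\dots,\pm\mathbf il_6)=\mathrm{Cov}(l).$$
Also, $W(\pm x_1,\dots,\pm x_6)$ is the volume of the hyperideal tetrahedron with dihedral angles $x$, where each $f_i$ surrounds a vertex. At $w(z)$,
$$\prod_i\sin\alpha_i=\prod_j\sin\beta_j,\qquad\prod_i\sin\alpha_i\cdot\sum_j(\cot\alpha_j+\cot\beta_j)=\tfrac12\sqrt{-\det\mathbb G(\mathbf iz)}.$$

**Theorem 2.2** ([BDKY], [C]). We have $|J|\le e^{(v_8+o(1))/h}$ on $X^6$. For each $\rho>0$ there is $\delta>0$ such that $|J(x)|\le e^{(v_8-\delta)/h}$ when $|x|\ge\rho$ and $r$ is large.

For colorings not of hyperideal type, the strict bound is the form of [BDKY, Theorem 1.2] recorded in [MWYY, §2.5]. For the others, the growth rate is at most the volume of the corresponding tetrahedron [C]. By the Schläfli formula, that volume is less than $v_8$ unless $x=0$.

## 3 Holomorphic interpolation of the quantum $6j$-symbols

Let $\Gamma=\{(\mathbf iy,0,\dots,0):|y|\le4\}$, and let
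$$\Omega=\Gamma+\{z:|\operatorname{Re}z|,|\operatorname{Im}z|<2\rho\}.$$
We decrease $\rho>0$ finitely many times. All constants in this section are absolute. Put
$$I(z)=\frac1h\int_{-\pi/8}^{\pi/8}F(z,w)\,dw,\qquad\varphi(y)=\frac\pi2y+4\bar g\Big(\frac y4\Big).$$

**Lemma 3.1.** The function $W$ extends holomorphically to $\Omega$ and is even in each variable. It satisfies $W(\mathbf il)=\mathrm{Cov}(l)$ and $W(\mathbf iy,0,\dots,0)=\varphi(y)$ for $y\ge0$. Uniformly on $\Omega$,
$$I(z)=\sqrt{r/8}\,\big(-\det\mathbb G(\mathbf iz)\big)^{-1/4}e^{W(z)/h}(1+O(h)).\tag{3.1}$$
We have $\partial_kW=-\frac12z_k\,a_k(z)$, with $a_k$ holomorphic and $a_k(0)=1$. The real part of $\operatorname{Hess}W$ is uniformly negative definite. There is $c>0$ such that, for $z,z^*\in\Omega$,
$$\operatorname{Re}W(z)\le\operatorname{Re}\big(W(z^*)+\nabla W(z^*)\cdot(z-z^*)\big)-c\|\operatorname{Re}(z-z^*)\|^2+c^{-1}\|\operatorname{Im}(z-z^*)\|^2.\tag{3.2}$$

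*Proof.* For $z\in\Gamma$ and real $w$, (2.8) gives $V=\frac\pi2|y|+4g_{y/4}(\frac\pi4+w)$. This has a unique nondegenerate maximum on $[-\frac\pi8,\frac\pi8]$, at $w=0$. So $w(z)$ and $W$ extend to a neighborhood of $\Gamma$, where the saddle point method applies uniformly. The identities of Theorem 2.1 persist by analytic continuation. By (2.6),
$$F=e^{V/h}\prod_i(4\sin\alpha_i\sin\beta_i)^{-1/4}(1+O(h)).$$
Since $\partial_w^2V=-\sum(\cot\alpha_j+\cot\beta_j)$, Theorem 2.1 gives (3.1).

By evenness, $\operatorname{Hess}W$ is diagonal on $\Gamma$, with entries $-\frac12\partial\phi_k/\partial l_k$. By (2.4) and (2.5), these are negative, and they equal $-\frac12$ at $0$. Shrinking $\Omega$ and applying Taylor's formula gives the rest. ∎

We next let the first color be complex. Fix a small $\eta>0$, and let $x'\in X^5$ be small in terms of $\eta$. Change signs so that $x'$ encodes even colors. The numbers $T_3,T_4,Q_3,Q_4$ do not involve the first color. For $|\operatorname{Re}z|\le\pi-\eta$, put
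$$J_1(z,x')=\sum_{k=\max(T_3,T_4)}^{\min(Q_3,Q_4)}F\big((z,x'),w_k\big).$$
Here $\alpha_i+\beta_j$ stays in a compact subset of the strip, and all the other arguments of $\psi$ have real part less than $\pi$. Thus $J_1$ is holomorphic in $z$.

**Lemma 3.2.** The function $J_1$ is even in $z$, and $J_1(x,x')=J(x,x')$ for $x\in X$ with $|x|\le\pi-\eta$.

*Proof.* If $x$ encodes an even color, the additional terms of $J_1$ vanish at the zeros of $\psi$. So it suffices to prove evenness.

Put $\mathsf s(y)=1/\psi(h(y+\frac12))$ and $(y)_m=\{y\}\cdots\{y+m-1\}$. Then
$$\mathsf s(y+m)=\mathsf s(y)\,(y+1)_m,\qquad\mathsf s(y)\,\mathsf s(\tfrac r2-1-y)=1.$$
Let a bar denote the substitution $z\mapsto-z$. For $\{i,i'\}=\{1,2\}$,
$$\bar T_{i'}=Q_3+Q_4-T_i-\tfrac r2+1,\qquad\bar Q_{i'}=T_3+T_4-Q_i+\tfrac r2-1.\tag{3.3}$$
These relations are symmetric in $T_3,T_4$ and in $Q_3,Q_4$. So we may assume that $k$ runs from $T_3$ to $Q_3=T_3+p$. Then $J_1=\Sigma\cdot\prod_{i,j}\mathsf s(Q_j-T_i)^{1/2}$, where
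$$\Sigma(z)=\frac{\Phi(z)}{\prod_{j=1}^4\mathsf s(T_3-T_j)\,\mathsf s(Q_j-T_3)},\qquad\Phi(z)=\sum_{m=0}^p\prod_{j=1}^4\frac{(T_3-Q_j)_m}{(T_3-T_j+1)_m}.$$
Since $\sum Q_j-\sum T_i=r-2$, the series $\Phi$ is a terminating balanced ${}_4\phi_3$ in base $q^2$.

Sears' transformation [GR, (III.15)] says that, for balanced parameters, the series with parameters $(-p,a,b,c;d,e,f)$ equals
$$\frac{(e-a)_p(f-a)_p}{(e)_p(f)_p}$$
times the series with parameters $(-p,a,d-b,d-c;\,d,1+a-e-p,1+a-f-p)$.

Apply this with $a=T_3-Q_4+r$ and $d=T_3-T_4+1$. By (3.3), the four changed parameters are those of $\Phi(-z)$, up to odd multiples of $r/2$. The resulting four signs $(-1)^m$ cancel. Hence
$$\frac{\Phi(z)}{\Phi(-z)}=\prod_{i=1}^2\frac{(Q_4-T_i+1)_p}{(T_3-T_i+1)_p}=\prod_{i=1}^2\frac{\mathsf s(T_3-T_i)}{\mathsf s(T_3-\bar T_i)\,\mathsf s(Q_3-T_i)\,\mathsf s(Q_4-T_i)}.$$
Also $\mathsf s(\bar Q_{i'}-T_3)=1/\mathsf s(Q_i-T_4)$. It follows that $\Sigma(-z)=R(z)\Sigma(z)$, where $R$ is the product of the eight factors $\mathsf s(Q_j-T_i)$ that depend on $z$. Applying this twice gives $R(-z)=1/R(z)$. Since $R$ is positive for real $z$, the function $R^{1/2}\Sigma$ is even. ∎

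For $|x|\le\pi$ and $0\le y\le4$, put
$$\mathcal M(x,y)=\max\Big\{\bar g(1),\ \max_{0\le s\le\pi/2}\big(2g_{y/4}(s)+2g_{y/4}(s-\tfrac x2)\big)\Big\}.$$
This function is continuous and equals $\bar g(1)$ at $x=\pm\pi$. It is strictly less than $4\bar g(y/4)$ when $x\ne0$.

**Lemma 3.3.** Let $z=x+\mathbf iy$ with $0\le y\le4$, and let $r$ be large.

1. Given $\eta,\nu>0$, if $|x'|$ is small enough and $|x|\le\pi-\eta$, then $h\log|J_1(z,x')|\le\frac\pi2y+\mathcal M(x,y)+\nu$.
2. After shrinking $\Omega$, there is $\delta>0$ such that $J_1=I\cdot(1+O(e^{-\delta/h}))$ at $(z,x')\in\Omega$.
3. If $\eta$ and $|x'|$ are small enough, $x\in X$ and $|x|\ge\pi-\eta$, then $h\log|J(x,x')|\le\bar g(1)$.

*Proof.* Regard the summand of $J_1$ as a function $f$ of $u=\alpha_3$. The summation points are real and spaced by $h$. Let $s_-$ and $s_+$ lie $h/2$ beyond the extreme ones. They are within $O(|x'|+h)$ of $0$ and $\frac\pi2$.

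Fix $\tau>2$ with $4\bar g(\tau-2)\le\bar g(1)$. Let $\mathcal C_0,\mathcal C_+,\mathcal C_-$ go from $s_-$ to $s_+$ along three sides of a rectangle, at heights $y/4$, $\tau$ and $-\tau$. By the residue theorem,
$$J_1=\frac1h\int_{\mathcal C_0}f\,du-\frac1h\sum_\pm\int_{\mathcal C_\pm}\frac{f\,du}{1+e^{\mp2\pi\mathbf i(u-s_-)/h}}.$$
At $u=s+\mathbf it\in\mathcal C_\pm$, the kernel is $O(e^{-2\pi|t|/h})$.

Up to $O(|x'|)$, the $\alpha_i$ and $\beta_j$ are $u$, $\frac\pi2-u$, $u-\frac z2$ and $\frac\pi2-u+\frac z2$, each twice. The sums $\alpha_i+\beta_j$ are $\frac\pi2$ eight times and $\frac\pi2\pm\frac z2$ four times each, so their contributions to $V$ cancel. By (2.7) and (2.8), up to an error that is arbitrarily small with $|x'|$ and $h$,
$$h\log|f(s+\mathbf it)|\le\pi|t|+\pi|\tfrac y2-t|+2g_t(s)+2g_{y/2-t}(s-\tfrac x2).$$
Including the kernels, the first two terms become $\frac\pi2y$ on $\mathcal C_0$ and $\mathcal C_-$, and $\frac\pi2y-2\pi\min(t,\frac y2)$ on $\mathcal C_+$.

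On the vertical sides we may take $s\in\{0,\frac\pi2\}$. There $g_t(s)=0$ and $g_{y/2-t}(s-\frac x2)\le g_{y/2-t}(\frac{|x|}2)$. Using (2.9), the exponent of the integrand is at most:

- $\frac\pi2y+2g_{y/4}(\frac{|x|}2)$ on all six vertical sides;
- $\frac\pi2y+\bar g(1)$ on the horizontal sides of $\mathcal C_\pm$;
- $\frac\pi2y+2g_{y/4}(s)+2g_{y/4}(s-\frac x2)$ on the horizontal side of $\mathcal C_0$.

The first bound is the value of the third at one of $s=0,\frac\pi2$. This proves (1).

On the horizontal side of $\mathcal C_0$, the variable $w$ is real, and the part $|w|\le\frac\pi8$ contributes $I(z,x')$. For small $x$ and $x'$, all the other parts have exponent below $\varphi(y)$ by a uniform amount. Comparing with (3.1) proves (2).

For (3), the standard estimate $h\log|\{m\}!|=-\Lambda(hm)+O(h\log r)$ [GL] bounds each term of $J$ by $e^{(V+o(1))/h}$. The real function $V$ is uniformly continuous. It vanishes identically in $w$ at $(\pm\pi,0,\dots,0)$, because $g_0(s)+g_0(s\pm\frac\pi2)=0$. ∎

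**Proposition 3.4.** After shrinking $\Omega$, there are $\delta>0$ and holomorphic functions $\widetilde J$ on $\Omega$ that are even in each variable and satisfy (3.1). Lemma 3.3(2) holds with $\widetilde J$ in place of $I$, and for large $r$,
$$\big|J(x)-\mathbf 1_{|x|<\rho}\,\widetilde J(x)\big|\le e^{(v_8-\delta)/h}\qquad(x\in X^6).\tag{3.4}$$

*Proof.* By (3.1), the function $f(z)=I(-z_1,z_2,\dots,z_6)/I(z)-1$ is bounded by $1$ on $\Omega$ for large $r$. By Lemmas 3.2 and 3.3(2), it is exponentially small at the even colorings near $0$. These form a grid of spacing $2h$.

Consider first a holomorphic function of one variable, bounded by $1$ on $|\zeta|<\rho$ and by $e^{-\delta/h}$ on such a grid. Let $\rho'<\min(\rho/10,\delta/4)$, and interpolate at the $m=\lfloor\rho'/h\rfloor$ grid points nearest $0$. On $|\zeta|\le\rho'$, the moduli of the Lagrange basis polynomials sum to at most
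$$\frac{(3\rho'/h)^{m-1}}{(m-1)!}\le e^{3\rho'/h}.$$
By Hermite's formula, the remainder is $O(2^{-m})$. So the function is exponentially small on $|\zeta|\le\rho'$.

Applying this to one variable after another shows that $f$ is exponentially small on a fixed polydisc about $0$. By the tetrahedral symmetry of $I$, the same holds for the other five reflections. The three circles theorem propagates these estimates to a smaller neighborhood of $\Gamma$.

Let $\widetilde J$ be the average of $I$ over the $64$ sign changes. Then $\widetilde J/I-1$ is exponentially small. Finally, (3.4) follows from Lemmas 3.2 and 3.3(2), the bound $W\le v_8$ on real points, and Theorem 2.2. ∎

From now on $\rho$ and $\delta$ are fixed. We may assume that $|a_k(z)-1|\le\frac1{10}$ for $|z|\le\rho$, and decrease $c$ so that $24\pi^2c\le\delta/4$.

## 4 Growth rate of the state sums

Let the slots of a finite set $T$ of tetrahedra be labeled by $E$, with $e$ occurring $d_e\ge1$ times. Let $P_e\in\mathbb R$ and $\sigma_e=\sqrt{d_e^2+4P_e^2}$. Put
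$$Z=\sum_{x\in X^E}\prod_e\omega_e(x_e)\,e^{\mathbf iP_ex_e^2/2h}\prod_tJ(x_t),\qquad S(z)=\sum_tW(z_t)+\frac{\mathbf i}2\sum_e(P_ez_e^2+\theta_ez_e).$$
We assume one of the following.

- **(A)** $\theta_e^\infty<\varepsilon_0\sigma_e$ for all $e$. In this case all labels are called ordinary, and $d_e'=0$.
- **(B)** All $P_e=0$, and the hypotheses of Theorem 1.5 hold. In a special tetrahedron, we number the exceptional slot first.

**Theorem 4.1.** There are absolute constants $\varepsilon_0,\varepsilon_1>0$ such that, under (A) or (B),
$$Z=\frac{r^{(|E|+|T|)/2}}{\sqrt{\mathcal D}}\prod_{e\in E}e^{\mathbf i\mu_ez_e^*}\prod_{e\in E_{2\pi}}\big(1-e^{2\mathbf in_ez_e^*}\big)\;e^{S(z^*)/h}\,(1+O(h)).$$
Here $z^*$ is the critical point of Lemma 4.2, and
$$\mathcal D=8^{|T|}\det\big(-\operatorname{Hess}S(z^*)\big)\prod_t\sqrt{-\det\mathbb G(\mathbf iz_t^*)}.$$

The proof needs Lemmas 4.2, 4.3 and 4.4. We first choose $\varepsilon_0$. Exceptional edges then have valence at most $D=2\pi/\varepsilon_0$. We next choose $\rho_1$ and $\delta_1$ in Lemma 4.4, and finally $\varepsilon_1$. Note that
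$$\theta_e/\sigma_e\le2\pi\varepsilon_1\quad\text{if $e$ is ordinary and }d_e'>0.\tag{4.1}$$

**Lemma 4.2.** For large $r$, the function $S$ has a critical point $z^*=x^*+\mathbf iy^*$ with all $z_t^*\in\Omega$. For ordinary $e$,
$$|z_e^*|\le4\theta_e/\sigma_e,\qquad y_e^*\le4\theta_ed_e/\sigma_e^2.$$
For exceptional $e$, we have $y_e^*\le3$. Each $y_e^*$ is positive, and is bounded away from $0$ if $\theta_e^\infty>0$. In case (B), $x^*=0$ and $y^*$ is the length vector of a polyhedral metric with cone angles $\theta$.

*Proof.* In case (A), let $a_e(z)$ be the sum of the $a_k(z_t)$ over the slots of $e$, so that $|a_e-d_e|\le d_e/10$. The critical point equations are
$$z_e=\frac{\mathbf i\theta_e}{a_e(z)-2\mathbf iP_e}.$$
The right side maps the polydisc of radius $4\varepsilon_0$ holomorphically into the polydisc of radius $2\varepsilon_0$, so it has a unique fixed point. The bounds follow from $y_e^*=\theta_e\operatorname{Re}a_e/|a_e-2\mathbf iP_e|^2$.

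In case (B), put $z=\mathbf il$. By Lemma 3.1, the equations say that the dihedral angles around $e$ sum to $\theta_e$. Consider the box where $0\le l_e\le4\theta_e/d_e$ for ordinary $e$ and $0\le l_e\le3$ for exceptional $e$.

On the face $l_e=0$, the angle sum is $0$. On the opposite face it is at least $\theta_e$, for the following reasons. If $e$ is ordinary, at least half of its slots lie in non-special tetrahedra, where the angle is at least $0.9\,l_e$, and the other angles are nonnegative. If $e$ is exceptional, each of its at least three angles exceeds $2\pi/3$, by (2.5), (4.1) and $\cosh\frac32>2$.

The Poincaré–Miranda theorem gives a solution. The lower bounds follow because each dihedral angle is $O(l_e)$. ∎

Define
$$K_e(z)=\frac{\sin n_ez}{\mathbf i\cos(\pi z/h)}=e^{\mathbf i(\theta_e/2h+\mu_e)z}\,\frac{1-e^{2\mathbf in_ez}}{1+e^{2\pi\mathbf iz/h}}.\tag{4.2}$$
Let $\mathcal C(R,y)$ go from $-R$ to $R$ along three sides of a rectangle of height $y>0$. All radii $R$, including those in cutoff functions, are tacitly rounded to multiples of $h$.

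**Lemma 4.3.** Let $R<\pi$, and let $f$ be even and holomorphic on $|\operatorname{Re}z|\le R$, $|\operatorname{Im}z|\le y$. Then
$$\sum_{x\in X,\ |x|<R}\omega_e(x)f(x)=\frac1h\int_{\mathcal C(R,y)}K_e(z)f(z)\,dz.$$
If $y$ stays in a compact subset of $(0,\infty)$, then $K_e(z)=O(e^{-\theta_e\operatorname{Im}z/2h})$ on $\mathcal C(R,y)$.

*Proof.* The function $K_ef$ is odd, so the integral is half the clockwise integral around the full rectangle. The residue at $x\in X$ is $\frac{\mathbf ih}\pi\omega_e(x)f(x)$. The bound follows from (4.2), since $e^{2\pi\mathbf iz/h}>0$ on the vertical sides. ∎

The *star* of an exceptional edge $e$ consists of the $k=d_e$ tetrahedra around it. Write $x'=(x'_1,\dots,x'_k)$ for the values on their other slots, and put
$$B_e(x')=\sum_{x\in X}\omega_e(x)\prod_{s=1}^kJ(x,x'_s),\qquad\widetilde B_e(z')=\frac1h\int_{-\rho+\mathbf iy}^{\rho+\mathbf iy}K_e(z)\prod_{s=1}^k\widetilde J(z,z'_s)\,dz.$$

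**Lemma 4.4.** There are $\rho_1\in(0,\rho)$ and $\delta_1>0$, depending only on $D$, with the following property. For $|x'|<\rho_1$ and $y$ in a compact subset of $(0,4]$,
$$B_e(x')-\widetilde B_e(x')=O\big(e^{(k\varphi(y)-\theta_ey/2-\delta_1)/h}\big).$$

*Proof.* Since $k\pi\ge\theta_e$,
$$k\varphi(y)-\tfrac12\theta_ey\ \ge\ \tfrac12(k\pi-\theta_e)y+4k\bar g(1)\ \ge\ 4k\bar g(1).\tag{4.3}$$
Choose $\eta$ so that Lemma 3.3(3) applies and $\mathcal M(\pm(\pi-\eta),\cdot)\le2\bar g(1)$. The terms with $|x|\ge\pi-\eta$ have exponent at most $k\bar g(1)$, so they are negligible by (4.3). By Lemmas 3.2 and 4.3, the remaining terms sum to
$$\frac1h\int_{\mathcal C(\pi-\eta,y)}K_e(z)\prod_sJ_1(z,x_s')\,dz.$$
Apply Lemma 3.3(1) with a small $\nu\le\bar g(1)$. On the vertical sides, the exponent is at most $\frac12(k\pi-\theta_e)y+3k\bar g(1)$, which is again negligible. On the top side with $|\operatorname{Re}z|\ge\rho$, there is a uniform gap because $\mathcal M<4\bar g(y/4)$.

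On the rest of the top side, replace $J_1$ by $\widetilde J$. By Proposition 3.4 and (3.2), the error has exponent at most $k\varphi(y)-\frac12\theta_ey-\delta+O(D\rho_1)$. This suffices for small $\rho_1$. ∎

*Proof of Theorem 4.1.* Fix a small $\kappa>0$, and use the contour height $y_e^*+\kappa$ for every $e$. Unlike the other constants, $\kappa$ may depend on all the data except $r$. So may the constants in $O(\kappa)$. The letter $A$ denotes absolute constants.

**Step 1: decomposition.** A *cell* is a non-special tetrahedron or a star. Summing over the exceptional variables first turns the product over tetrahedra into a product over cells. Write the factor of each cell as $\mathbf 1_{|x|<\rho}\widetilde J$ or $\mathbf 1_{|x'|<\rho_1}\widetilde B_e$, plus a remainder, and expand the product.

In a given term, call a cell *bad* if it contributes its remainder, and *good* otherwise. Call an ordinary label *frozen* if it occurs in a bad cell.

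If an ordinary $e$ is not frozen, then $x_e$ is restricted to $|x_e|<\rho_e$, where $\rho_e=\rho_1$ if $d'_e>0$ and $\rho_e=\rho$ otherwise. Moreover, the summand is $\omega_e(x_e)$ times an even holomorphic function of $x_e$. Lemma 4.3 turns this sum into an integral over $\mathcal C(\rho_e,y_e^*+\kappa)$. The frozen variables remain summed over $X$.

**Step 2: the error terms.** Let $z$ be a point of such a mixed sum and integral. For the exceptional edge $e$ of a bad star, set $z_e=z_e^*$. Write $z-z^*=\Delta x+\mathbf i\Delta y$ and
$$\ell_t=\operatorname{Re}\big(W(z_t^*)+\nabla W(z_t^*)\cdot(z_t-z_t^*)\big).$$
Since $z^*$ is critical,
$$\sum_t\ell_t+\sum_e\operatorname{Re}\frac{\mathbf i}2(P_ez_e^2+\theta_ez_e)=\operatorname{Re}S(z^*)-\sum_eP_e\Delta x_e\Delta y_e.\tag{4.4}$$
We bound the exponent $h\log|\cdot|$ of each factor, up to $o(1)$.

- The factor of a label not summed inside a bad star has exponent at most $\operatorname{Re}\frac{\mathbf i}2(P_ez_e^2+\theta_ez_e)$, by Lemma 4.3.
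- A tetrahedron in a good cell has exponent at most $\ell_t-c\|\Delta x_t\|^2+c^{-1}\|\Delta y_t\|^2$, by (3.2).
- A bad non-special tetrahedron has exponent at most $v_8-\delta\le\ell_t-c\|\Delta x_t\|^2-\frac\delta2$. This uses $\ell_t\ge v_8-A\varepsilon_0$ and $24\pi^2c\le\delta/4$.
- A bad star of $e$ has exponent at most
$$\sum_{t\in\text{star}}\ell_t-\tfrac12\theta_ey_e^*-\tfrac12\delta_1+c_1\|x'\|^2+O(\kappa),\qquad c_1:=4(Dv_8+\delta_1)/\rho_1^2.$$

To justify the last bound, note that $\sum\ell_t\ge d_e\varphi(y_e^*)-AD\varepsilon_1$ by (4.1). If $|x'|<\rho_1$, apply Lemma 4.4. Otherwise use $|B_e|\le e^{(Dv_8+o(1))/h}$ and (4.3).

Choose $\varepsilon_1$ so that $c(d_e-d'_e)-c_1d_e'\ge\frac c2d_e$ for ordinary $e$. Recall that $x^*=0$ when stars are present, and note that
$$|P_e\Delta x_e\Delta y_e|\le\frac c4d_e\Delta x_e^2+\frac{P_e^2}{cd_e}\Delta y_e^2.$$
Suppose there are $N_0$ bad tetrahedra and $N_1$ bad stars. By (4.4), the total exponent is at most
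$$\operatorname{Re}S(z^*)-\frac\delta2N_0-\frac{\delta_1}2N_1+\sum_{e\text{ ordinary}}\Big(-\frac c4d_e\Delta x_e^2+\frac{\sigma_e^2}{cd_e}\Delta y_e^2\Big)+O(\kappa).\tag{4.5}$$

If $z_e$ lies on a top side, then $\Delta y_e=\kappa$. Otherwise $e$ is frozen or $z_e$ lies on a vertical side, and $-y_e^*\le\Delta y_e\le\kappa$. By Lemma 4.2, the cost of such a label, up to $O(\kappa)$, is at most
$$\frac{\sigma_e^2}{cd_e}(y_e^*)^2\le\frac{16\,\theta_e^2d_e}{c\,\sigma_e^2}\le\frac{32\pi}c\cdot\frac{\theta_e}{\sigma_e}.$$
This is at most $A\varepsilon_0$. By (4.1), it is at most $A\varepsilon_1$ if $d_e'>0$.

Charge each frozen label to a bad cell containing it. A tetrahedron is charged at most $6A\varepsilon_0\le\delta/4$, and a star at most $5DA\varepsilon_1\le\delta_1/4$. On a vertical side, $|\Delta x_e|\ge\rho_e/2$, so the gain in (4.5) is at least $c\rho_e^2/16$. For small $\varepsilon_0$ and $\varepsilon_1$, this is at least twice the cost. None of these conditions on $\varepsilon_0,\varepsilon_1$ involves $T$, $E$ or $P$.

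Hence, if some cell is bad or some variable lies on a vertical side, the exponent is at most $\operatorname{Re}S(z^*)-\delta_2+O(\kappa)$, with $\delta_2>0$ absolute. The number of terms is polynomial in $r$, so their total is negligible for small $\kappa$.

**Step 3: the leading term.** What remains is
$$h^{-|E|}\int\prod_eK_e(z_e)\,e^{\mathbf iP_ez_e^2/2h}\prod_t\widetilde J(z_t)\,dz,$$
taken over the product of the top sides. For $0\le\Delta y_e\le\kappa$, inequality (3.2) gives
$$\operatorname{Re}S(z)\le\operatorname{Re}S(z^*)-\tfrac c2\|\Delta x\|^2+O(\kappa^2).$$
In (4.2), drop the denominator, and also drop $1-e^{2\mathbf in_ez}$ if $e\notin E_{2\pi}$. The dropped factors are $1+O(e^{-c'\kappa/h})$, with $c'>0$ independent of $\kappa$. For small $\kappa$ we have $c'\kappa>O(\kappa^2)$, so the error is negligible.

Now lower the contour to $\operatorname{Im}z=y^*$. The boundary terms are negligible by the same inequality. For $e\in E_{2\pi}$, the height $y_e^*$ is bounded below. So, uniformly in $n_e$, the factor $1-e^{2\mathbf in_ez_e}$ is bounded on a fixed neighborhood of the contour and bounded away from $0$ at $z^*$.

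The real part of $\operatorname{Hess}S$ is negative definite. The saddle point method and (3.1) give the stated formula, since $h^{-1}\sqrt{2\pi h}=\sqrt r$. ∎

## 5 Asymptotic expansion of the relative Reshetikhin–Turaev invariants

### 5.1 Deformations of fundamental shadow link complements

The complement is a union of blocks, each made of two regular ideal octahedra, glued along thrice-punctured spheres. Subdividing the octahedra gives a geometric ideal triangulation. The solution of its gluing equations with $\mathrm H(u_e)=-2\mathbf iz_e$ is local: the shapes in the block $t$ are holomorphic functions of $z_t$ alone [PW2]. This reflects the fact that the structure on a thrice-punctured sphere is determined by its three boundary holonomies.

Only finitely many such functions occur. After decreasing the absolute constant $\varepsilon_0$, all the shapes therefore have positive imaginary part when $|z|\le4\varepsilon_0$.

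For real $z$ with negative entries, [WY, §3.1], Theorem 2.1 and the Schläfli formula give
$$\mathrm H(v_e)=-2\,\partial_e\sum_tW(z_t)-\mathbf i\iota_ez_e.$$
By analytic continuation, this holds on the whole polydisc. Therefore
$$\mathrm H(m_e)=\mathbf i\theta_e-2\,\partial_eS(z).\tag{5.1}$$
So at $z^*$ the completion is a cone manifold $M_\theta$, and $\mathrm H(\gamma_e)=2\mathbf iz_e^*+\mathbf iq_e\theta_e$.

Let $\Phi$ now denote the Neumann–Zagier potential, which satisfies $\partial\Phi/\partial\mathrm H(u_e)=\mathrm H(v_e)/2$. Integrating gives
$$\frac\Phi{\mathbf i}=2\sum_tW(z_t)+\frac{\mathbf i}2\sum_e\iota_ez_e^2+\mathbf i\,\mathrm{CS}_0,$$
where $\mathrm{CS}_0$ is the Chern–Simons invariant of the complete structure. By [WY1, §2.2], and analytic continuation in $\theta$,
$$\mathrm{Vol}+\mathbf i\,\mathrm{CS}=\frac\Phi{\mathbf i}-\sum_e\frac{\mathrm H(u_e)\mathrm H(v_e)}{4\mathbf i}+\sum_e\frac{\theta_e\mathrm H(\gamma_e)}4=2S(z^*)+\frac{\mathbf i}4\sum_eq_e\theta_e^2+\mathbf i\,\mathrm{CS}_0.\tag{5.2}$$

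### 5.2 Proof of Theorem 1.2

Write $\doteq$ for equality up to a factor of norm $1$ that does not depend on the colors. The surgery formula of [WY1] reads
$$\mathrm{RT}_r\doteq\Big(\frac{2\sin h}{\sqrt r}\Big)^{|E|-|T|}\prod_eq^{\frac{q_eb_e(b_e+2)}2}\sum_{\mathbf a\text{ even}}\prod_e\mathrm H(a_e,b_e)(-1)^{\frac{\iota_ea_e}2}q^{\frac{P_ea_e(a_e+2)}2}\prod_t(6j)_t.$$
For even $a$ and $b$,
$$(-1)^{\iota_ea/2}q^{P_ea(a+2)/2}\doteq e^{\mathbf iP_ex^2/2h},\qquad q^{q_eb(b+2)/2}\doteq e^{\mathbf iq_e(\theta^2/8h+\mu\theta/2)}.$$
By evenness, the sum over even colorings is $2^{-|E|}$ times the sum over $X^E$. So (2.10) and (2.11) give
$$\mathrm{RT}_r\doteq r^{-(|E|+|T|)/2}\prod_ee^{\mathbf iq_e(\theta_e^2/8h+\mu_e\theta_e/2)}\cdot Z.$$
Apply Theorem 4.1 in case (A). By (5.1), $\partial\mathrm H(m)/\partial\mathrm H(u)=-\mathbf i\operatorname{Hess}S$. Hence, by (2.1), $\mathcal D$ equals $\mathbb T$ up to a power of $\mathbf i$. Also,
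$$\mathbf i\mu_ez_e^*+\tfrac{\mathbf i}2q_e\mu_e\theta_e=\tfrac12\mu_e\mathrm H(\gamma_e),\qquad e^{2\mathbf in_ez_e^*}=e^{-n_e\mathrm H(u_e)}.$$
Together with (5.2), this proves the theorem. ∎

*Proof of Corollary 1.3.* For $\mathbf b=0$ we have $\theta_e=2\pi$, $\mu_e=-1$ and $n_e=1$. The factor belonging to $e$ is then $\pm2\sinh(\mathrm H(u_e)/2)$. Apply (2.3). ∎

## 6 Asymptotic expansion of the relative Turaev–Viro invariants

### 6.1 Proof of Theorem 1.5

By definition, $\mathrm{TV}_r=\sum_{\mathbf a}\prod_e\mathrm H(a_e,b_e)\prod_t(6j)_t$. This is $2^{\operatorname{rank}\mathrm H_2(N;\mathbb Z_2)}$ times the same sum over even colorings [Y, proof of Proposition 4.1]. By (2.10) and (2.11),
$$\mathrm{TV}_r=2^{\operatorname{rank}\mathrm H_2(N;\mathbb Z_2)}(-1)^{\chi(r+1)/2}(2\sin h)^{-\chi}\,r^{-|T|}\,Z,$$
with all $P_e=0$. Apply Theorem 4.1 in case (B). By Lemma 4.2, $N_\theta$ exists and $z^*=\mathbf il$. Therefore
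$$S(z^*)=\sum_t\mathrm{Cov}(l_t)-\frac12\sum_e\theta_el_e=\mathrm{Vol}(N_\theta),\qquad-\operatorname{Hess}S(z^*)=\frac12\Big(\frac{\partial\theta_e}{\partial l_{e'}}\Big).$$
By (2.2), $\mathcal D=|\mathbb T|$. Since $2\sin h=\frac{4\pi}r(1+O(r^{-2}))$, the theorem follows. ∎

### 6.2 Proof of Corollary 1.6

Take $d_0>2D+2/\varepsilon_1$. In case 1 there are no exceptional edges.

In case 2, each edge $e$ of the triangulation traces a closed non-backtracking walk of length $d_e$ in the dual graph. Since the graph is simple, $d_e\ge3$. A passage through a vertex, that is, a pair of faces of a tetrahedron, determines a slot and hence the edge.

The walk of an exceptional edge has length at most $D$, so it is a cycle traversed once. Distinct exceptional edges give distinct cycles, and these are more than $d_0-2D$ apart. Hence no tetrahedron has two exceptional slots.

The walk of an ordinary edge cannot use two consecutive edges of an exceptional cycle. It therefore meets these cycles in runs of at most two vertices. The path between successive runs, together with the cycles at its ends, is a connected subgraph containing two cycles. So this path has more than $d_0-2D$ edges, and
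$$d_e'\le\frac{2d_e}{d_0-2D}\le\varepsilon_1d_e.$$

For $\mathbf b=0$ the metric $N_\theta$ is smooth with totally geodesic boundary, and $e^{l_e}(1-e^{-2l_e})=2\sinh l_e$. Now (2.3) gives the stated formula.

In the model of [PR], the dual graph is a uniformly random simple 4-regular graph on $|T|$ vertices. The expected number of its subgraphs with at most $d_0$ edges and more edges than vertices is $O(1/|T|)$. So case 2 holds with probability tending to $1$. ∎
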